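\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\parskip \medskipamount
\newcommand{\ep}{\varepsilon}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\newcommand{\err}{\mathsf e}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Var}{Var}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}

\title{On the mixing time of the interchange process\\ and the spectrum of the random walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the interchange process on any connected weighted graph with $n$ vertices mixes by time $(1+o(1))\max_j \log(nj)/(2\lambda_j)$, where $\lambda_1\le\lambda_2\le\cdots$ are the nonzero Laplacian eigenvalues. This is the exact cutoff time on all vertex-transitive graphs, on Ramanujan and random regular graphs of every fixed degree, and on complete $d$-ary trees. In particular, among transposition shuffles with a given spectral gap, random transpositions is asymptotically a slowest one.
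\end{abstract}

\section{Introduction}
Few card shuffles have a mixing time that is known to first order. Among shuffles by transpositions, the main examples are the complete graph \cite{DS}, the path \cite{Lacoin,TY} and the cycle \cite{Defant}, and the proofs depend on special features of these graphs. The spectrum of the walk performed by a single card is much easier to find. For complete $d$-ary trees it was computed by Nestoridi and Nguyen \cite{NN}, who deduced a lower bound on the mixing time of the whole deck and conjectured that it is sharp.

Here we show that the one-card spectrum gives an upper bound on every graph, and that this bound is exact on all sufficiently homogeneous graphs. Consider a connected graph on $V=\{1,\dots,n\}$ with symmetric weights $c(x,y)\ge0$. In the \emph{interchange process}, card $a$ starts at vertex $a$, and the cards at $x$ and $y$ are exchanged at rate $c(x,y)$. Let $\sigma_t(a)$ be the position of card $a$ at time $t$, let $\mu_t$ be the law of $\sigma_t\in S_n$, and let
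\[
d(t)=\frac12\sum_{\sigma\in S_n}\Big|\mu_t(\sigma)-\frac1{n!}\Big|.
\]
The generator is $-\cL$, where $\cL=\cL[c]=\sum_{x<y}c(x,y)(1-(xy))$. A single card has transition matrix $P_t=e^{-tL}$, where $L$ is the weighted Laplacian, with eigenvalues $0=\lambda_0<\lambda_1\le\dots\le\lambda_{n-1}$.

Caputo, Liggett and Richthammer \cite{CLR} proved that $\cL$ has spectral gap $\lambda_1$. Oliveira \cite{Oliveira} conjectured that the deck mixes, up to a constant factor, as fast as $n$ independent walks, and so in time $O(\lambda_1^{-1}\log n)$. Bounds of this order are known for the hypercube and other products \cite{HS}, and a direct comparison with independent walks is known for a small number of cards \cite{HP}. For general graphs, the octopus method of \cite{AK,HKS} gives $O(\lambda_1^{-1}\log^2n)$; see \cite{Alon}. Cutoff on grids and hypercubes was announced in \cite{CM}. The work closest to ours is that of Hermon, Kozma and Salez \cite{HKS}. They prove cutoff at $\log n/(2\lambda_1)$ for the exclusion process, in which the cards have only two colors, under a heat kernel bound that excludes expanders.

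Put $\Theta(t)=\sum_{j\ge1}e^{-t\lambda_j}$ and define $t_*$ by
\begin{equation}\label{eq:tstar}
n\,\Theta(2t_*)=1.
\end{equation}
This is the natural time for $n$ independent walks started at distinct vertices, whose $\chi^2$-distance from equilibrium is $\prod_x nP_{2t}(x,x)-1\le e^{n\Theta(2t)}-1$. We will check in Section \ref{sec:app} that
\begin{equation}\label{eq:formula}
t_*=(1+o(1))\max_{1\le j<n}\frac{\log (nj)}{2\lambda_j}.
\end{equation}
Our main result is the following.

\begin{theorem}\label{thm:main}
Let $0<\ep<1$.
\begin{enumerate}[label=(\alph*)]
\item There is $n_0(\ep)$ such that every connected weighted graph with $n\ge n_0(\ep)$ vertices satisfies
\[
d\big((1+\ep)t_*\big)\le\ep .
\]
\item Consider a sequence of connected weighted graphs with $n\to\infty$ such that
\begin{equation}\label{eq:hom}
\max_xP_t(x,x)\le n^{o(1)}\cdot\frac1n\sum_xP_t(x,x)\quad\text{uniformly for }t_*/2\le t\le t_*.
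\end{equation}
Then $d((1-\ep)t_*)\to1$. Thus the interchange process has cutoff at $t_*$.
\end{enumerate}
\end{theorem}

Some hypothesis is needed in (b): a clique with one pendant vertex mixes in time $O(1/\lambda_1)$. The theorem has the following consequences.

\begin{theorem}\label{thm:app}
Consider connected graphs with $n\to\infty$.
\begin{enumerate}[label=(\alph*)]
\item For arbitrary weights, the interchange process mixes by time $(1+o(1))\lambda_1^{-1}\log n$. The complete graph attains this bound.
\item On vertex-transitive weighted graphs, there is cutoff at the time \eqref{eq:formula}.
\item Fix $d\ge3$. On $d$-regular graphs with unit weights and $\lambda_1\ge d-2\sqrt{d-1}-o(1)$, there is cutoff at
\[
\frac{\log n}{d-2\sqrt{d-1}}.
\]
This covers all Ramanujan graphs and, with high probability, random $d$-regular graphs.
\item On trees with unit weights whose degrees and diameter are $n^{o(1)}$, there is cutoff at $\log n/(2\lambda_1)$. For fixed $d$, the lazy shuffle of \cite{NN} on the complete $d$-ary tree has cutoff at $\frac1{d-1}n^2\log n$, as conjectured there.
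\end{enumerate}
\end{theorem}

The gap alone does not determine the answer in (b). For the product of two complete graphs of sizes $n^\theta$ and $n^{1-\theta}$, where $0<\theta<1/2$, the cutoff time is $\frac{1+\theta}{2}\lambda_1^{-1}\log n$.

The \emph{level} of a partition $\rho$ of $n$ is $n-\rho_1$. Let $\lambda(\rho)$ be the least eigenvalue of $\cL$ in the irreducible representation $V_\rho$. Along the way we prove a sharp bound at all levels $o(n)$.

\begin{theorem}\label{thm:level}
For every $\ep>0$ there is $\delta>0$ such that, on every connected weighted graph, $\lambda(\rho)\ge(1-\ep)k\lambda_1$ for every $\rho$ of level $k\le\delta n$.
\end{theorem}

Alon \cite{Alon} proved $\lambda(\rho)\ge ck\lambda_1$ for $k\le n/2$, with a small constant $c$. The constant $1-\ep$ was obtained in \cite{HKS} for two-row diagrams, under their heat kernel bound.

The proof of Theorem \ref{thm:main}(a) has two parts. At levels up to $\delta n$, we compare the trace of $e^{-t\cL}$ with that of independent particles. Particles far from all others move almost freely, and the remaining ones are controlled by negative dependence. At higher levels we do not seek sharp eigenvalue bounds. Instead we show that, for $p$ close to $1$, the logarithm of the $L^p$ norm of the density falls from order $n\log n$ to nearly order $n$ by time $t_*$. After that, weak eigenvalue bounds suffice.

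The rate of this fall is the main difficulty. As long as the norm is large, the position of a typical card can be partly inferred from the other cards, even after some of them are hidden. We hide the cards on a sparse random network of long paths and slide a tagged card along these paths. The network inherits expansion from the graph, so the tagged card escapes the set in which it was inferred to lie. The sampling loses a factor of two in the rate. This loss affects only the bulk of the spectrum, where \eqref{eq:tstar} leaves exactly a factor of two to spare.

We do not determine the cutoff window or the limit profile, and these seem especially interesting for Ramanujan graphs. It also remains to find the first order of the mixing time when \eqref{eq:hom} fails.

Throughout, $C$ and $c$ denote positive absolute constants. Parameters such as $\ep,\gamma,p$ are fixed, $n$ is large in terms of them, and the terms $o(1)$ in the upper bound are uniform over graphs.

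\section{The spectrum of $\cL$}
In this section we prove the eigenvalue estimates, including Theorem \ref{thm:level}. We will often use the following consequence of the octopus inequality \cite{CLR}, proved in \cite[Proposition 3]{HKS}: in every unitary representation of $S_n$,
\begin{equation}\label{eq:octopus}
\cL[P_s]\le s\cL\qquad(s>0).
\end{equation}

\subsection{Diagrams with a long first row}
Let $\Omega_k\subset V^k$ be the set of $k$-tuples of distinct vertices. Functions on $\Omega_k$ are extended by zero to $V^k$. Let $E$ be the $n\times n$ matrix with all entries $1/n$, and put $\hat L=\min(L,2)+2E$, where the minimum is applied to the eigenvalues. A subscript $i$ means that a matrix acts on coordinate $i$. We write $\tr_{\cN}e^{-A}$ for the trace of the exponential of the compression of $-A$ to $\ell^2(\cN)$.

\begin{lemma}\label{lm:trace}
For every $\ep>0$ there are $\delta\in(0,1/2)$ and $T_0$ such that, for $1\le k\le\delta n$ and $T\ge T_0$,
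\[
\tr_{\Omega_k}\exp\Big(-T\Big(\cL+4\sum_{i=1}^kE_i\Big)\Big)\le k!\,e^{\ep Tk}\big(\tr e^{-T\hat L}\big)^k .
\]
\end{lemma}

We first draw the consequences. Letting $T\to\infty$ gives, as quadratic forms on $\ell^2(\Omega_k)$,
\begin{equation}\label{eq:sparsegap}
\cL+4\sum_iE_i\ge(1-\ep)k\qquad\text{if }\lambda_1\ge1.
\end{equation}
Let $\rho$ have level $k\le n/2$, let $d_\rho=\dim V_\rho$, and let $\bar\rho$ be $\rho$ without its first row. By the branching rule, $V_\rho$ occurs $d_{\bar\rho}$ times in $\ell^2(\Omega_k)$ and does not occur in $\ell^2(\Omega_{k-1})$. Hence every $E_i$ vanishes on these copies. Rescaling so that $\lambda_1=1$, we get Theorem \ref{thm:level} from \eqref{eq:sparsegap}. Since $d_\rho\le\binom nkd_{\bar\rho}$, the lemma also gives
\begin{equation}\label{eq:leveltrace}
\sum_{\rho\text{ of level }k}d_\rho\tr_{V_\rho}e^{-T\cL}\le\big(ne^{\ep T}\tr e^{-T\hat L}\big)^k .
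\end{equation}

\begin{proof}[Proof of Lemma \ref{lm:trace}]
The case $k=1$ is clear, so let $k\ge2$. Put $s=\ep/8$ and $K=P_s$. Replacing the weights by $K/s$ decreases $\cL$, by \eqref{eq:octopus}, and lowers the eigenvalues of $\hat L$ by at most $2s$. We may therefore assume that $L=(1-K)/s$, with $K$ symmetric, stochastic and entrywise positive, and prove the bound with $\ep/2$ in place of $\ep$.

\emph{Step 1: separating the crowded particles.}
The stochastic matrix $\Gamma=\sum_{j\ge0}2^{-j-1}K^j$ satisfies $K\le4\Gamma$ and $K\Gamma\le2\Gamma$ entrywise. For $\mathbf x\in V^k$ put $w_i(\mathbf x)=\sum_{j\ne i}\Gamma(x_i,x_j)$. Let $M\ge1$, and choose $\tau$ at random with $\log(1/\tau)$ uniform on $[M,2M]$. Call particle $i$ \emph{crowded} if $w_i>\tau$. Let $I(\mathbf x)$ be the set of crowded particles, and let $\one_I$ be the projection onto $\{\mathbf x\in\Omega_k:I(\mathbf x)=I\}$. Let $\cL_I$ be the interchange operator of the particles in $I$ alone. We claim that on $\ell^2(\Omega_k)$,
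\begin{equation}\label{eq:local}
\cL+4\sum_iE_i\ge\E_\tau\sum_I\one_I\Big(\cL_I+\sum_{i\notin I}\hat L_i\Big)\one_I-\eta k,\qquad \eta=\frac{C}{sM}+C\delta e^{2M}.
\end{equation}

First we bound the entries of $\cL$ that change $I$. If $i$ is not crowded, then $\sum_{j\ne i}K(x_i,x_j)\le4\tau$. So exchanges of two particles that change $I$ have total rate at most $4\tau k/s$. For a jump $\mathbf x\to\mathbf x'$ to a vacant vertex, write $w_j'=w_j(\mathbf x')$. Then
\[
\P_\tau\big(I(\mathbf x)\ne I(\mathbf x')\big)\le\frac1M\sum_j\Big|\log\frac{w'_j}{w_j}\Big|\le\frac1M\sum_j\frac{|w_j'-w_j|}{\sqrt{w_jw_j'}} .
\]
For fixed $\mathbf x$ and $j$, the inequality $K\Gamma\le2\Gamma$ gives $\sum_{i,y}K(x_i,y)|w_j'-w_j|\le6w_j$, where the sum is over jumps $x_i\to y$. Indeed, the terms $i=j$ and the terms $i\ne j$ each contribute at most $3w_j$. Using
\[
\frac{2|f(\mathbf x)f(\mathbf x')|}{\sqrt{w_jw_j'}}\le \frac{f(\mathbf x)^2}{w_j}+\frac{f(\mathbf x')^2}{w_j'}
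\]
and symmetry, we obtain $\cL\ge\E_\tau\sum_I\one_I\cL\one_I-Ck/(sM)$.

Next, each move of $\cL_I+\sum_{i\notin I}L_i$ from a state with $I(\mathbf x)=I$ is either a move of $\cL$, or a jump of one particle onto another, at least one of the two not being crowded. The latter have total rate at most $8\tau k/s$. Comparing Dirichlet forms,
\[
\one_I\cL\one_I\ge\one_I\Big(\cL_I+\sum_{i\notin I}L_i-\frac{8\tau k}s\Big)\one_I .
\]

Finally, fix $i$ and all coordinates but the $i$-th. Let $I_0$ be the crowded set when particle $i$ is removed, and let $\theta n$ be the number of values of $x_i$ for which $I(\mathbf x)\ne I_0$. Both $1/\tau$ and the density of $\tau$ are at most $e^{2M}$, and $\Gamma$ is stochastic. Hence $\E_\tau\theta\le2\delta e^{2M}$. On this line of $V^k$, Cauchy--Schwarz gives $\sum_I\|E_i\one_If\|^2\le2\|E_if\|^2+3\theta\|f\|^2$. Thus $4E_i\ge2\E_\tau\sum_I\one_IE_i\one_I-12\delta e^{2M}$. As $L+2E\ge\hat L$, this proves \eqref{eq:local}.

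\emph{Step 2: factorizing the trace.}
The function $\tr\exp$ is convex and monotone, so it suffices to bound the trace for each fixed $\tau$ and $I$. Put $\ell=|I|$. For $z\in V^{I^c}$ let
\[
\cN_z=\{\mathbf x\in V^I\text{ with distinct entries}:\ w_i(\mathbf x,z)>\tau\text{ for all }i\in I\}.
\]
Enlarging the domain from $\{I(\cdot)=I\}$ to $\{(\mathbf x,z):\mathbf x\in\cN_z\}$ increases the trace. Apply the Golden--Thompson inequality to $\sum_{i\notin I}\hat L_i$ and $\cL_I+u\one_{\{\mathbf x\notin\cN_z\}}$, and let $u\to\infty$. The second operator is block diagonal in $z$, so the trace is at most
\begin{equation}\label{eq:GT}
\big(\tr e^{-T\hat L}\big)^{k-\ell}\max_z\tr_{\cN_z}e^{-T\cL_I}.
\end{equation}

\emph{Step 3: the crowded particles.}
Fix $\cN=\cN_z$, and write $T=mr$ with $m$ an integer and $T_0\le r\le2T_0$. The set $A_t$ occupied by the particles of $I$ is an exclusion process. Liggett's inequality \cite[Proposition VIII.1.7]{Liggett} gives $\E_A\prod_{y\in A_r}g(y)\le\prod_{x\in A}P_rg(x)$ for all $g\ge0$. We turn this into a bound by a permanent, in the spirit of \cite{Gurvits}. For $|A|=|B|=\ell$, Sinkhorn scaling writes $P_r(x,y)=a(x)D(x,y)b(y)$ on $A\times B$, with $D$ doubly stochastic. Taking $g=\one_B/b$ and using the van der Waerden bound $\per D\ge e^{-\ell}$, we get
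\[
\P_A(A_r=B)\le\prod_{x\in A}a(x)\prod_{y\in B}b(y)\le e^\ell\per P_r[A,B].
\]
These permanents are the entries of $P_r^{\otimes\ell}$ on symmetric functions, and $\cN$ is invariant under permutations of the coordinates. The trace on $\cN$ is a sum of probabilities of returning without leaving $\cN$. Forgetting the labels, and checking membership in $\cN$ only at multiples of $r$, gives
\begin{equation}\label{eq:killed}
\tr_{\cN}e^{-T\cL_I}\le\ell!\,e^{\ell m}\tr\big(\one_\cN P_r^{\otimes\ell}\one_\cN\big)^m .
\end{equation}

For $J\subset I$ put $E_J=\prod_{j\in J}E_j$. The norm of $\one_\cN E_J\one_\cN$ is the largest probability of landing in $\cN$ when the coordinates in $J$ are resampled uniformly and the others are fixed. In any configuration of $\cN$ there is $J'\subset J$ with $|J'|\ge|J|/4$ such that each $j\in J'$ receives at least $\tau/2$ of its weight $w_j$ from particles outside $J'$. To see this, take a uniformly random subset of $J$; each of its members receives at least half of its weight from outside the subset with probability at least $1/2$. A union bound over $J'$ and Markov's inequality now give
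\[
\|\one_\cN E_J\one_\cN\|\le\big(2(2\delta e^{2M})^{1/4}\big)^{|J|}\le e^{-2r^2|J|},
\]
provided $\delta$ is small in terms of $M$ and $T_0$.

Let $\hat P=e^{-r\hat L}$. The matrices $P_r,\hat P,E$ commute, $P_r\le\hat P+E$, and $e^{-2r}\le\hat P\le1$. Thus $P_r^{\otimes\ell}\le\sum_{J\subset I}E_J\prod_{i\in I\setminus J}\hat P_i$. A term with $|J|\le\ell/r$ is at most $e^{2\ell}\hat P^{\otimes\ell}$. Any other term, compressed to $\cN$, is at most $e^{-2r\ell}\le\hat P^{\otimes\ell}$. Therefore
\[
\one_\cN P_r^{\otimes\ell}\one_\cN\le(2e^2)^\ell\,\one_\cN\hat P^{\otimes\ell}\one_\cN ,
\]
and \eqref{eq:killed} is at most $\ell!\,(2e^3)^{\ell m}(\tr e^{-T\hat L})^\ell$. Summing \eqref{eq:GT} over $I$, the trace in the lemma is at most
\[
k!\,e^{\eta Tk}(4e^3)^{Tk/T_0}\big(\tr e^{-T\hat L}\big)^k.
\]
It remains to choose $M$ and $T_0$ large, and then $\delta$ small.
\end{proof}

\subsection{Diagrams close to a hook}
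\begin{lemma}\label{lm:hook}
Suppose $\lambda_1\ge1$. Let $\rho$ have level $k\ge1$ and at most $k/8$ boxes outside its first $\ell$ rows and first $\ell$ columns. Then
\[
\lambda(\rho)\ge\frac{k}{8\log(36\ell^2n/k)} .
\]
\end{lemma}

\begin{proof}
Let $j\le k/8$ be the number of these boxes. Take an even letter for each of the first $\ell$ rows, an odd letter for what remains of each of the first $\ell$ columns, and $j$ further even letters, which we call rare. By Pieri's rule, $V_\rho$ embeds in the span of the words with the corresponding content, where $S_n$ acts by signed permutations \cite{BR}. In the graded tensor power,
\[
(xy)=\sum_{\alpha,\alpha'}(-1)^{|\alpha'|}e^x_{\alpha\alpha'}e^y_{\alpha'\alpha}\qquad(x\ne y),
\]
where the contraction $e^x_{\alpha\alpha'}$ replaces the letter $\alpha'$ at $x$ by $\alpha$, up to a sign. Let $f\in V_\rho$ be a unit vector, and let $\pi_x$ be the $f^2$-probability of a rare letter at $x$, so that $\sum_x\pi_x=j$. Separating the at most $4\ell^2$ terms with no rare letter, we find vectors $u_x,v_y$ of norm at most $2\ell$ such that
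\[
|\langle f,(xy)f\rangle-\langle u_x,v_y\rangle|\le\pi_x+\pi_y\qquad(x\ne y).
\]
The element $\sum_{x\ne y}(xy)$ acts as twice the sum of the contents of $\rho$, which is at most $n(\rho_1-1)$. Hence $\frac1n\sum_{x\ne y}(1-\langle f,(xy)f\rangle)\ge k$. The matrix $P_s-E$ has norm at most $e^{-s}$ and absolute row sums at most $2$. By \eqref{eq:octopus},
\[
2s\langle f,\cL f\rangle\ge\sum_{x\ne y}P_s(x,y)\big(1-\langle f,(xy)f\rangle\big)\ge k-4j-9\ell^2ne^{-s}.
\]
Take $s=\log(36\ell^2n/k)$.
\end{proof}

\begin{lemma}\label{lm:three}
For every $\eta>0$ there is $r>0$ such that the following holds when $\lambda_1\ge1$ and $n$ is large. Color $V$ with three colors. Let $g$ be the density of the image of this coloring under $\sigma_r$, with respect to the uniform law on colorings with the same class sizes. Then $\E g^2\le e^{\eta n}$.
\end{lemma}

\begin{proof}
The permutation module on these colorings has dimension at most $3^n$. It contains only diagrams with at most three rows, with multiplicities polynomial in $n$. Such a diagram of level $k$ has dimension at most $\binom nk2^k$. So the levels up to $\delta n$ have total dimension at most $e^{\eta n/2}$ if $\delta$ is small. The projection onto them has constant diagonal, by transitivity. On the other levels $\cL\ge c_\delta n$ for some $c_\delta>0$, by Lemma \ref{lm:hook}. Thus $\E g^2\le e^{\eta n/2}+3^ne^{-2rc_\delta n}$.
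\end{proof}

\section{Proof of Theorem \ref{thm:main}}
\subsection{Proof of Theorem \ref{thm:main}(a)}
In this subsection and in Section \ref{sec:Lp}, we rescale the weights so that $t_*=\frac12\log n$. Then $\sum_{j\ge1}n^{-\lambda_j}=1/n$. In particular, at most $n^{1-\eta}$ nonzero eigenvalues are below $2-\eta$. Consequently,
\begin{equation}\label{eq:bulk}
\lambda_1\ge1,\qquad \tr P_u\le(e^{-2u}+o(1))\,n\quad\text{for each fixed }u>0.
\end{equation}

For a set $S$ of cards and $1<p<2$, define
\[
h_S^t(\sigma)=n^{|S|}\,\P(\sigma_t|_S=\sigma|_S),\qquad D_S(t)=\frac1{p-1}\log\E\big[h_S^t(\sigma_t)^{p-1}\big],\qquad\beta(t)=\max_{S\ne\emptyset}\frac{D_S(t)}{|S|}.
\]
We also view $h^t_S$ as a density with respect to the uniform measure on $V^S$, so that $D_S=\frac p{p-1}\log\|h_S^t\|_p$. The function $\beta$ is continuous and nonincreasing, and $\beta(0)=\log n$. Put $\beta_0=(\log n)^{1/4}$.

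\begin{lemma}\label{lm:Lp}
For every $\gamma\in(0,1)$ there is $p\in(1,2)$ such that $\beta\big((\frac12+\gamma)\log n\big)\le\beta_0$ for all large $n$.
\end{lemma}

We postpone the proof to Section \ref{sec:Lp} and deduce the upper bound.

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
Fix $\gamma\in(0,1)$, and let $t_1=(\frac12+\gamma)\log n$ and $g=n!\mu_{t_1}$. Norms here refer to the uniform probability on $S_n$, and $\Pi_k$ is the projection onto level $k$. As $\hat L\ge1$, we have $\tr e^{-2t_1\hat L}\le n^{-2\gamma}\tr n^{-\hat L}\le2n^{-1-2\gamma}$. Plancherel's formula and \eqref{eq:leveltrace}, with $\gamma/3$ in place of $\ep$, give $\delta>0$ such that
\begin{equation}\label{eq:low}
\|\Pi_kg\|_2^2\le(2n^{-\gamma})^k\qquad(1\le k\le\delta n).
\end{equation}
Lemma \ref{lm:Lp}, applied to the whole deck, gives $\|g\|_p^p\le e^{(p-1)\beta_0n}$. Hence $g'=g\one_{\{g\le e^{2\beta_0n}\}}$ satisfies $\|g-g'\|_1\le e^{-(p-1)\beta_0n}$. We will show that
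\begin{equation}\label{eq:goal}
\sum_{k\ge1}\big\|e^{-(\gamma\log n)\cL}\,\Pi_kg'\big\|_2^2=o(1).
\end{equation}
This implies $d((1+4\gamma)t_*)=o(1)$, as required. Put $k_0=n(\log n)^{-7/8}$.

\emph{Levels $k\le k_0$.} The range of $\Pi_k$ has dimension at most $n^{2k}$, and $\Pi_k$ has constant diagonal. So $\|\Pi_k(g-g')\|_2\le n^{k_0}\|g-g'\|_1\le e^{-n}$. With \eqref{eq:low}, these levels contribute $o(1)$.

\emph{Levels $k_0<k\le\delta n$.} The operator $\sum_{|S|=k}\E[\,\cdot\mid\sigma|_S]$ is positive and central. On a diagram of level $k$ it is the scalar $\binom nkd_{\bar\rho}/d_\rho\ge1$, and it vanishes on higher levels. Since $0\le g'\le g$, \eqref{eq:low} gives
\[
\|\Pi_kg'\|_2^2\le\sum_{|S|=k}\big\|\E[g\mid\sigma|_S]\big\|_2^2\le2^{n+1}.
\]
On these levels $\cL\ge k_0/2$ by \eqref{eq:sparsegap}. They contribute at most $n2^{n+1}e^{-\gamma k_0\log n}=o(1)$.

\emph{Levels $k>\delta n$.} Since $\|g'\|_2^2\le e^{2\beta_0n}$, it is enough to prove $\lambda(\rho)\ge c_\gamma n/\sqrt{\log n}$ for some $c_\gamma>0$. Let $\ell=\lceil e^{\sqrt{\log n}}\rceil$, and let $j$ be the number of boxes outside the first $\ell$ rows and columns. If $j\le k/8$, apply Lemma \ref{lm:hook}. Otherwise we use multiplicities, as in \cite{SX}. These $j$ boxes form a diagram with hook lengths at most $2n/\ell$, so
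\[
\log d_\rho\ge\log\frac{j!}{(2n/\ell)^j}\ge c\,\delta n\sqrt{\log n}.
\]
Let $v\in V_\rho$ be a unit eigenvector for $\lambda(\rho)$ and put $\psi(\sigma)=\langle v,\sigma v\rangle$. Then $|\psi|\le1$ and $\|\psi\|_2^2=1/d_\rho$. By H\"older's inequality,
\[
e^{-t_1\lambda(\rho)}=\E[g\psi]\le e^{\beta_0n}\,d_\rho^{-(p-1)/p},
\]
which gives the bound on $\lambda(\rho)$. This proves \eqref{eq:goal}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(b)}
We use a linear statistic, as in Wilson's method \cite{Wilson}, but one that involves all the eigenfunctions.

\begin{proof}
For any functions $g_a$ on $V$,
\begin{equation}\label{eq:var}
\Var\sum_ag_a(\sigma_t(a))\le2\sum_a\Var g_a(\sigma_t(a)).
\end{equation}
Indeed, at most two of the martingales $P_{t-u}g_a(\sigma_u(a))$, $0\le u\le t$, jump at any time, and we may compare quadratic variations. Letting $t\to\infty$ gives \eqref{eq:var} for a uniform permutation too.

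We may assume $\ep\le1/2$. Put $t=(1-\ep)t_*$ and $F(\sigma)=\sum_a(P_t(a,\sigma(a))-1/n)$. The mean of $F$ is $\Theta(2t)$ under $\mu_t$ and $0$ under the uniform law. Let $M=\max_{x,y}P_t(x,y)=\max_xP_t(x,x)$. By \eqref{eq:var}, both variances are at most $2M\Theta(2t)$. Chebyshev's inequality gives $d(t)\ge1-16M/\Theta(2t)$.

Let $X=n\Theta(2t)$. Since $2t_*\lambda_1\ge\log n$, we have $X\ge n^\ep$. By Cauchy--Schwarz, $\Theta(t)\le\sqrt X$. So \eqref{eq:hom} gives
\[
\frac M{\Theta(2t)}\le n^{o(1)}\frac{1+\sqrt X}{X}\longrightarrow0.\qedhere
\]
\end{proof}

\section{Proof of Lemma \ref{lm:Lp}}\label{sec:Lp}
Fix $t>0$ and a set $S$ attaining the maximum in $\beta(t)$. Write $\beta=\beta(t)$, $k=|S|$ and $h_F=h_F^t$. Let $f$ be the unit vector of $\ell^2(S_n)$ proportional to $h_S^{p/2}$, and put $\cE=\langle f,\cL f\rangle$. Let $\nu$ be the law of $\sigma|_S$ under $f^2$. It is the law of $\sigma_t|_S$ tilted by $h_S^{p-1}$. The elementary inequality $(u-v)(u^{p-1}-v^{p-1})\ge\frac{4(p-1)}{p^2}(u^{p/2}-v^{p/2})^2$ gives
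\begin{equation}\label{eq:deriv}
D_S'(t)\le-\frac4p\,\cE .
\end{equation}
We will prove two lower bounds on $\cE$. The first loses a logarithm, while the second has the constant that we need.

\begin{lemma}\label{lm:energy}
\begin{enumerate}[label=(\alph*)]
\item For fixed $p$ and large $n$, if $\beta\ge\beta_0$ then $\cE\ge k/\big(4\log(10^8\beta^{-1}\log n)\big)$.
\item For all $\gamma,b\in(0,1)$ there are $r>0$ and $p_0\in(1,2)$ with the following property. For fixed $p\le p_0$ and large $n$, if
\[
t>r,\qquad\beta\ge b\log n,\qquad D_S(t-r)\le D_S(t)+2rk,
\]
then $\cE\ge(\frac12-\gamma)k$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lm:Lp}, given Lemma \ref{lm:energy}]
Choose $b$ with $2b\log(10^8e/b)\le\gamma/4$. Take $r$ and $p_0$ from part (b) for $\gamma/8$ and $b$. Put $v=2-\gamma$, and choose $p\le p_0$ with $pv<2-\gamma/2$.

Suppose that $\beta(t')>b\log n$ at $t'=r+v^{-1}\log n$. On $[0,r]$ the function $\beta(u)+vu$ is at most $\log n+vr=vt'$. So its maximum on $[0,t']$ is attained at some $t>r$, and $\beta(t)>b\log n$. For a maximizing set $S$ at this time,
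\[
D_S(u)\le k\beta(u)\le D_S(t)+vk(t-u)\qquad(0\le u\le t).
\]
Thus part (b) applies, and also $D_S'(t)\ge-vk$. By \eqref{eq:deriv}, $pv\ge2-\gamma/2$, a contradiction. Hence $\beta(t')\le b\log n$.

The function $\beta$ is a maximum of finitely many smooth functions on $(0,\infty)$. By part (a) and \eqref{eq:deriv}, $\beta'\le-1/(2\log(10^8\beta^{-1}\log n))$ almost everywhere on $\{\beta\ge\beta_0\}$. So $\beta$ falls from $b\log n$ to $\beta_0$ within time $2b\log(10^8e/b)\log n\le\frac\gamma4\log n$. Since $1/v\le\frac12+\frac\gamma2$, the lemma follows.
\end{proof}

\subsection{Located cards}
For $F\subset S$ define the following functions of $\sigma|_F$:
\[
\phi(F)=\log h_F-\frac\beta2|F|,\qquad W(F)=\sum_{F'\subset F}e^{\phi(F')} .
\]
Since $h_{F\cup a}\le nh_F$, we have $\phi(F\cup a)\le\phi(F)+\log n$. Say that a card $a\in S$ is \emph{located by $F$} if
\[
W(F\cup a)\ge2W(F\setminus a).
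\]
This event does not depend on whether $a\in F$. The average of $W(F\cup a)-W(F\setminus a)$ over all $n$ positions of $a$ is $e^{-\beta/2}W(F\setminus a)$. Therefore, given $\sigma|_{F\setminus a}$, there are at most $ne^{-\beta/2}$ positions at which $a$ is located.

To count the cards that are not located, put, for $A\subset F\subset S$,
\[
\Lambda(F,A)=\max_{F'\subset F}\Big(\phi(F')+\frac\beta4|A\setminus F'|\Big)-\max_{F'\subset F}\phi(F').
\]
Sample $F'\subset F$ with probability $e^{\phi(F')}/W(F)$. A card of $F$ that is not located is missing from $F'$ with probability at least $1/2$. The mean of $e^{\beta|A\setminus F'|/4}$ is at most $2^ke^{\Lambda(F,A)}$. By Jensen's inequality,
\begin{equation}\label{eq:count}
\#\{a\in A\text{ not located by }F\}\le\frac8\beta\big(\Lambda(F,A)+k\big).
\end{equation}
Let $\xi=\max_{F\subset S}\big(\phi(F)-\phi(S)+\frac\beta2|S\setminus F|\big)$. We have $\E_\nu(h_F/h_S)^{p-1}=e^{(p-1)(D_F-D_S)}$, and $D_F\le D_S-\beta|S\setminus F|$ by the choice of $S$. This gives the first of the two bounds
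\begin{equation}\label{eq:core}
\E_\nu e^{(p-1)\xi}\le2^k,\qquad\Lambda(F,F)\le|S\setminus F|\log n+\xi .
\end{equation}
For the second, the first maximum in $\Lambda(F,F)$ is at most $\phi(S)+\xi$, and the other is at least $\phi(F)\ge\phi(S)-|S\setminus F|\log n$.

We next relate $\cE$ to the motion of one card. A \emph{state} is a pair $z=(\sigma,a)\in S_n\times S$, and it is \emph{at} the vertex $\sigma(a)$. For $s>0$, put $K=P_s$ and
\[
Q\Psi(\sigma,a)=\sum_yK(\sigma(a),y)\,\Psi\big((\sigma(a)\,y)\sigma,\,a\big).
\]
In this chain the tagged card $a$ takes a step of $K$ and trades places with the card it finds. The matrix $Q$ is symmetric and stochastic. Let $\Phi(\sigma,a)=f(\sigma)$. Then $\|\Phi\|^2=k$, and the sum of $\Phi^2$ over the states at any one vertex is at most $1$. A transposition moves at most two cards of $S$, so \eqref{eq:octopus} gives
\begin{equation}\label{eq:tag}
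k-\langle\Phi,Q\Phi\rangle\le2\langle f,\cL[K]f\rangle\le2s\,\cE .
\end{equation}

Suppose that a set $F=F(\sigma)\subset S$ is given for each $\sigma$. Call $(\sigma,a)$ located if $a$ is located by $F$, and put $Z(\sigma,a)=(a,F\setminus a,\sigma|_{F\setminus a})$. For a function $\Psi\ge0$ on states and $x\in V$, define a vector $\bar\Psi_x$, indexed by the values $w$ of $Z$, by
\[
\bar\Psi_x(w)=\Big(\sum_{z\text{ at }x,\ Z(z)=w}\Psi(z)^2\Big)^{1/2}.
\]
Both parts of the next observation follow from Cauchy--Schwarz.

\begin{observation}\label{obs}
If $\theta$ is an injection from a set of states at $x$ into the states at $y$, and $\theta$ preserves $Z$, then $\sum_z\Psi(z)\Psi'(\theta z)\le\langle\bar\Psi_x,\bar\Psi'_y\rangle$. If $\Psi$ is supported on located states, then $\|\sum_x\bar\Psi_x\|^2\le ne^{-\beta/2}\|\Psi\|^2$.
\end{observation}

\subsection{Proof of Lemma \ref{lm:energy}(a)}
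Put $\ep=10^{-6}\beta/\log n$ and $e^{-s}=\ep/100$. All entries of $K$ are at most $e^{-s}+1/n\le\ep/50$. Let $B$ contain each of the $n$ cards independently with probability $\ep$, and let $F=S\setminus B$. Let $\Psi$ be the restriction of $\Phi$ to located states. Apply \eqref{eq:count} with $A=F$ and then \eqref{eq:core}. Since being located is independent of belonging to $B$,
\[
\E_B\|\Phi-\Psi\|^2\le\frac8{(1-\ep)\beta}\Big(\ep k\log n+\frac k{p-1}+k\Big)\le10^{-4}k .
\]
Let $Q_B$ be the symmetric matrix that keeps only those steps of $Q$ in which the tagged card trades places with another card lying in $B$. These steps preserve $Z$. Observation \ref{obs} and $\|K-E\|\le e^{-s}$ give
\[
\langle\Psi,Q_B\Psi\rangle\le\sum_{x,y}K(x,y)\langle\bar\Psi_x,\bar\Psi_y\rangle\le(e^{-s}+e^{-\beta/2})k\le\frac{\ep k}{50}.
\]
Each entry of $Q_B\Phi$ is a sum of independent terms, so $\E_B\|Q_B\Phi\|^2\le(\ep^2+\ep\max K)k\le2\ep^2k$. Also, $\E_BQ_B$ is $\ep$ times the off-diagonal part of $Q$. Therefore
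\[
\ep\Big(\langle\Phi,Q\Phi\rangle-\frac k{50}\Big)\le\E_B\langle\Psi,Q_B\Psi\rangle+2\E_B\langle\Phi-\Psi,Q_B\Phi\rangle\le\frac{\ep k}{20}.
\]
Hence $\langle\Phi,Q\Phi\rangle\le k/2$, and \eqref{eq:tag} gives $\cE\ge k/(4s)$.\qed

\subsection{Proof of Lemma \ref{lm:energy}(b)}
Let $\delta_0$ be the value of $\delta$ in Lemma \ref{lm:trace} for $\ep=1/4$. Suppose first that $k\le\delta_0n$, and view $f$ as a unit vector of $\ell^2(\Omega_k)$. By Jensen's inequality, $E_ah_S^{p/2}\le h_{S\setminus a}^{p/2}$. So $\|E_af\|^2\le e^{(p-1)(D_{S\setminus a}-D_S)}\le e^{-(p-1)\beta}$. Then \eqref{eq:sparsegap} gives $\cE\ge(\frac34-o(1))k$, which is enough.

From now on $k>\delta_0n$. Fix $s>0$ such that $\kappa=e^{-s}$ satisfies $1-\kappa\ge(1-\gamma)s$. We will choose $\ep$ small, and then an even integer $m$ large, both depending only on $\gamma$ and $b$. Put
\[
\alpha=\kappa^{2m},\qquad\Delta=\frac{\ep^2}{2\alpha(m+1)}.
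\]
We may assume $\ep\le1/10$, $\alpha\le\ep^2/2$ and $m\alpha\le1/10$. By \eqref{eq:bulk},
\begin{equation}\label{eq:HS}
\|K^m-E\|\le\kappa^m,\qquad\|K^m\|_{HS}^2=\tr P_{2sm}\le2\kappa^{4m}n.
\end{equation}
For a path $\omega=(\omega_0,\dots,\omega_m)$ put $K(\omega)=\prod_iK(\omega_{i-1},\omega_i)$. For a state $z$ at $\omega_0$, let $\omega z$ be the state reached when the tagged card follows $\omega$.

We build a random network, independent of the shuffle. Let $H$ and $H'$ be independent subsets of $V$, each containing every vertex independently with probability $\alpha$. Given these sets, let $\cP$ be a Poisson process of paths with intensity
\[
\frac\Delta\alpha K(\omega)\one_{\{\omega_0\in H,\ \omega_m\in H'\}}.
\]
Let $H_0$ contain each vertex of $H$ independently with probability $1/2$. The set $R$ of \emph{hidden} vertices consists of those that lie in $H$ or on a path of $\cP$, but not in $H_0$. Then
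\[
\E|R|\le\alpha n+\alpha\Delta(m+1)n\le\ep^2n .
\]
We locate cards by $F(\sigma)=\{a\in S:\sigma(a)\notin R\}$. Put also $A(\sigma)=\{a\in S:\sigma(a)\in H_0\}$.

By \eqref{eq:count} and \eqref{eq:core}, most cards are located. We need this for the cards on $H$, which are atypical because many paths around them are hidden. This is where the hypothesis on $D_S(t-r)$ is used.

\begin{lemma}\label{lm:hub}
There are $r$ and $p_0$, depending only on $\alpha$ and $\ep$, such that under the hypotheses of Lemma \ref{lm:energy}(b), the expected number of cards of $A$ not located by $F$ is at most $C\ep\alpha n/b$. The expectation is over the network and over $\nu$.
\end{lemma}

We finish the present proof first. For a state $z$ at $x$, let $\pi(z)$ be the probability that $z$ is not located, given $x\in H$. The set $R\setminus x$ does not depend on the coin that decides whether $x\in H_0$. So conditioning on $x\in H_0$ gives the same probability, and Lemma \ref{lm:hub} gives $\sum_z\Phi(z)^2\pi(z)\le C\ep n/b$. Let $\Phi_0=\Phi\one_{\{\pi\le1/10\}}$, which is not random. Then $\|\Phi-\Phi_0\|^2\le C\ep n/b$. Put $q=\langle\Phi_0,Q^m\Phi_0\rangle$. As $m$ is even, the spectral theorem and H\"older's inequality give
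\begin{equation}\label{eq:Jensen}
\frac{\langle\Phi,Q\Phi\rangle}k\le\Big(\frac qk\Big)^{1/m}+C\sqrt{\frac\ep{b\delta_0}} .
\end{equation}
We claim that
\begin{equation}\label{eq:q}
q\le C\big(\kappa^m+\Delta^{-1/2}\big)n\le C\ep^{-1}\sqrt m\,\kappa^mn .
\end{equation}
Given this, a small $\ep$ and then a large $m$ make the right side of \eqref{eq:Jensen} at most $\kappa+\gamma s$. By \eqref{eq:tag}, $2s\cE\ge(1-\kappa-\gamma s)k\ge(1-2\gamma)sk$, as desired.

To prove \eqref{eq:q}, consider
\[
\Sigma=\frac1{\alpha\Delta}\sum_{\omega\in\cP,\ \omega\subset R}\ \sum_{z\text{ at }\omega_0}\Phi_0(z)\Phi_0(\omega z).
\]
The expected number of copies of $\omega$ in $\cP$ is $\alpha\Delta K(\omega)$. Each copy avoids $H_0$, and so lies in $R$, with probability at least $\frac12(1-m\alpha)$. Hence $\E\Sigma\ge0.4\,q$. We split $\Sigma$ according to whether $z$ is located.

\emph{States that are not located.} For $z$ at $x$, let $N(z)=\Delta^{-1}\sum_{\omega\in\cP,\,\omega_0=x}\Phi_0(\omega z)$. Given $x\in H$, its mean is $Q^m\Phi_0(z)$. Conditioning on $H'$ and using Cauchy--Schwarz, its variance satisfies
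\[
v(z)\le\sum_{\omega:\,\omega_0=x}\Big(\frac1\Delta+\frac{K^m(x,\omega_m)}\alpha\Big)K(\omega)\,\Phi(\omega z)^2 .
\]
Thus $\sum_zv(z)\le n/\Delta+\|K^m\|_{HS}^2/\alpha\le n/\Delta+2\kappa^{2m}n$. The contribution of these states to $\E\Sigma$ is at most
\[
\sum_z\Phi_0(z)\Big(\pi(z)\,Q^m\Phi_0(z)+\sqrt{v(z)}\Big)\le0.1\,q+C\big(\kappa^m+\Delta^{-1/2}\big)n .
\]

\emph{Located states.} Let $\Psi$ be the restriction of $\Phi$ to located states, and let $\alpha\Delta M(x,y)$ be the number of paths of $\cP$ from $x$ to $y$. Moving along a path inside $R$ preserves $Z$. By Observation \ref{obs}, the contribution of located states to $\Sigma$ is at most $\sum_{x,y}M(x,y)\langle\bar\Psi_x,\bar\Phi_y\rangle$. All the vectors here have norm at most $1$. Let $\zeta$ and $\zeta'$ be the diagonal matrices $\one_H/\alpha$ and $\one_{H'}/\alpha$, and write $\|M\|_\square=\max_{u\in[-1,1]^V}\|Mu\|_1$. Grothendieck's inequality and the second part of Observation \ref{obs} bound this sum by
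\[
C\|M-\zeta E\zeta'\|_\square+\alpha^{-2}e^{-\beta/4}n .
\]
The last term is $o(n)$. For the first we follow the sampling argument of Rudelson and Vershynin \cite{RV}. If a random matrix $Y$ has independent rows, symmetrization and the contraction principle \cite[Chapters 4 and 6]{LT} give, with independent signs $\epsilon_x$,
\begin{align}
\E\|Y\|_\square&\le\max_u\E\|Yu\|_1+2\E\max_u\sum_x\epsilon_x(Yu)(x)\notag\\
&\le\max_u\E\|Yu\|_1+2\sum_y\Big(\sum_x\E Y(x,y)^2\Big)^{1/2}.\label{eq:sample}
\end{align}
Given $H$ and $H'$, the entries of $M-\zeta K^m\zeta'$ are independent and centered, with variances $\zeta_x\zeta'_yK^m(x,y)/(\alpha\Delta)$. Since $\E\sqrt{\zeta_x}=\sqrt\alpha$, the square root of the total variance of any row or column has mean at most $\Delta^{-1/2}$. So \eqref{eq:sample} gives
\[
\E\|M-\zeta K^m\zeta'\|_\square\le3n\Delta^{-1/2}.
\]
Next apply \eqref{eq:sample} to $\zeta(K^m-E)$, and then, given $\zeta$, to the transpose of $\zeta(K^m-E)\zeta'$. With \eqref{eq:HS} this gives
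\[
\E\|\zeta(K^m-E)\zeta'\|_\square\le n\kappa^m+4\sqrt{n/\alpha}\,\|K^m\|_{HS}\le7n\kappa^m .
\]
Altogether $0.4\,q\le0.1\,q+C(\kappa^m+\Delta^{-1/2})n$, which is \eqref{eq:q}.\qed

\subsection{Proof of Lemma \ref{lm:hub}}
We show that $\phi$ is essentially determined at time $t-r$, and that the last $r$ units of time make the cards on $H_0$ and $R$ look like uniformly chosen sets of cards.

Let $\P$ be the law of $(\sigma_{t-r},\sigma_t)$, and let $\Q$ be $\P$ tilted by $h_S^t(\sigma_t)^{p-1}$. Under $\Q$, the law of $\sigma_t|_S$ is $\nu$. Put $\err=2(p-1)n\log n$. Since $h_S^t\le n^n$ and $D_S\ge0$, we have $d\Q/d\P\le e^{\err/2}$. Let $\phi^-,\Lambda^-,\xi^-$ be defined like $\phi,\Lambda,\xi$, with the same $\beta$, but with $h_F^-=h_F^{t-r}(\sigma_{t-r})$ in place of $h_F=h^t_F(\sigma_t)$. Put $J_F=\log(h_F^-/h_F)$.

\emph{Step 1: comparing the two times.}
Let $\mathsf K$ be the conditional relative entropy of $\Q$ with respect to $\P$, given $\sigma_{t-r}$. The Gibbs variational principle gives a lower bound on $D_S(t-r)$, and it is an equality for $D_S(t)$. Subtracting the two,
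\[
\E_\Q J_S+\frac{\mathsf K}{p-1}\le D_S(t-r)-D_S(t)\le2rn .
\]
The positions of any fixed set of cards form a symmetric Markov chain. This implies, for $F\subset S$,
\[
\E_\P\big[e^{-J_F}\,\big|\,\sigma_t|_F\big]=1,\qquad\E_\P\,e^{J_F-J_S}=1 .
\]
For the second identity, condition on $\sigma_t|_S$. The factor $e^{-J_S}$ turns the backward kernel into the forward one, which maps $h_F^{t-r}$ to $h^t_F$. The first identity gives $\E_\Q e^{-J_S}=1$. Hence $\E_\Q J_S\ge0$, and
\begin{equation}\label{eq:KL}
\mathsf K\le2(p-1)rn,\qquad\E_\Q(J_S)_+\le2rn+1 .
\end{equation}
Summing over the positions of the cards in $F\cup F'$ also gives
\[
\E_\P\frac{h_F^-\,h^-_{F'}}{h^-_{F\cup F'}\,h^-_{F\cap F'}}\le1 .
\]
A nonnegative variable with $\P$-mean at most $1$ exceeds $e^{\err}$ with $\Q$-probability at most $e^{-\err/2}$. This allows a union bound over all $F,F'\subset S$. By \eqref{eq:core} and \eqref{eq:KL}, we also have $\xi\le\err$ and $J_S\le\err$ with $\Q$-probability $1-o(1)$. So with $\Q$-probability $1-o(1)$, for all $F,F'\subset S$,
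\begin{equation}\label{eq:close}
|\phi(F)-\phi^-(F)|\le2\err
\end{equation}
and
\begin{equation}\label{eq:regular}
\phi^-(F)+\phi^-(F')\le\phi^-(F\cup F')+\phi^-(F\cap F')+\err,\qquad\xi^-\le5\err .
\end{equation}
The conditions \eqref{eq:regular} depend only on $\sigma_{t-r}$.

\emph{Step 2: uniformly chosen cards.}
Fix a network with $|R|\le\ep n$ and $|H_0|\le\alpha n$, and a value of $\sigma_{t-r}$ satisfying \eqref{eq:regular}. We require $p_0$ to be so close to $1$ that $2\err\le\alpha\ep n\log n$.

Let $A_1,\dots,A_l$ be disjoint subsets of a set $F\subset S$, and let $F_i$ attain the first maximum in $\Lambda^-(F,A_i)$. Repeated use of \eqref{eq:regular} gives
\[
\sum_i\phi^-(F_i)\le\phi^-\Big(\bigcap_iF_i\Big)+(l-1)\Big(\max_{F'\subset F}\phi^-(F')+\err\Big).
\]
Moreover $\sum_i|A_i\setminus F_i|\le|F\setminus\bigcap_iF_i|$. Together with the second bound in \eqref{eq:core}, which holds for $\phi^-$ as well, this gives
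\begin{equation}\label{eq:uncross}
\sum_i\Lambda^-(F,A_i)\le\Lambda^-(F,F)+l\err\le|S\setminus F|\log n+(l+5)\err .
\end{equation}
Now let $F=F(\sigma)$ and $A=A(\sigma)$ for a uniformly random $\sigma\in S_n$. Given $\sigma^{-1}(R)$, there is room in its complement for $l=\lceil1/(2\alpha)\rceil$ disjoint random sets, each distributed as $\sigma^{-1}(H_0)$. By \eqref{eq:uncross},
\[
\E\Lambda^-(F,A)\le2\alpha(\ep n\log n+5\err)+\err\le3\alpha\ep n\log n .
\]
Composing $\sigma$ with a transposition changes $\Lambda^-(F,A)$ by at most $C\log n$. By Azuma's inequality for random permutations, the event
\[
\mathcal B=\{\Lambda^-(F,A)>4\alpha\ep n\log n\}
\]
has probability at most $e^{-2\eta n}$, where $\eta=c\alpha^2\ep^2$.

\emph{Step 3: the actual cards.}
Take $r$ from Lemma \ref{lm:three} for this $\eta$, and now use $\sigma=\sigma_t$ to define $F$ and $A$. Under $\P$, the permutation $\sigma_{t-r}\sigma_t^{-1}$ has law $\mu_r$ and is independent of $\sigma_{t-r}$. Apply Lemma \ref{lm:three} to the coloring of $V$ by $R$, $H_0$ and the rest. Cauchy--Schwarz gives $\P(\mathcal B\mid\sigma_{t-r})\le e^{-\eta n/2}$ on the event \eqref{eq:regular}. By the entropy inequality and \eqref{eq:KL},
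\[
\Q\big(\mathcal B\text{ and }\eqref{eq:regular}\big)\le\frac{\mathsf K+\log2}{\eta n/2}\le\ep ,
\]
if $p_0$ is close enough to $1$.

If \eqref{eq:close} holds and $\mathcal B$ fails, then $\Lambda(F,A)\le\Lambda^-(F,A)+4\err\le6\alpha\ep n\log n$. By \eqref{eq:count}, at most $50\alpha\ep n/b$ cards of $A$ are then not located. In all cases their number is at most $|H_0|$. Finally, $|R|>\ep n$ with probability at most $\ep$, and $|H_0|>\alpha n$ with probability $o(1)$. The expected number is therefore at most $50\alpha\ep n/b+2\ep\alpha n+o(n)$.\qed

\section{Proof of Theorem \ref{thm:app}}\label{sec:app}
We return to the original time scale and first verify \eqref{eq:formula}. Let $t_0$ be the maximum appearing there. From $nje^{-2t_*\lambda_j}\le1$ we get $t_*\ge t_0\ge\log n/(2\lambda_1)$. From $n\Theta(2t_0)\le\sum_{j<n}1/j$ we get $t_*\le t_0+\log(1+\log n)/(2\lambda_1)$.

\begin{proof}[Proof of Theorem \ref{thm:app}]
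On a vertex-transitive graph $P_t(x,x)$ does not depend on $x$, so \eqref{eq:hom} holds and (b) follows. For (a), the bound $\Theta(2t)\le ne^{-2\lambda_1t}$ gives $t_*\le\lambda_1^{-1}\log n$. This is an asymptotic equality for the complete graph.

For (c), put $\lambda=d-2\sqrt{d-1}$. By Serre's theorem \cite[Section 1.4]{DSV}, for each $\eta>0$ a positive proportion of the $\lambda_j$ are at most $\lambda+\eta$. Hence $\Theta(t)=n^{1+o(1)}e^{-\lambda t}$ uniformly for $t=O(\log n)$, and $t_*=(1+o(1))\lambda^{-1}\log n$. Since $P_t(x,x)\le1/n+e^{-\lambda_1t}$, condition \eqref{eq:hom} holds. Random regular graphs satisfy the hypothesis by Friedman's theorem \cite{Friedman}.

For (d), testing $L$ on the indicator of the largest branch at a centroid gives $\lambda_1\le n^{-1+o(1)}$. The integral $\int_0^\infty(P_u(x,x)-1/n)\,du$ is at most the average effective resistance from $x$, and so at most the diameter. The integrand is decreasing. Hence $P_t(x,x)\le n^{-1+o(1)}$ for all $t\ge1/\lambda_1$. This gives \eqref{eq:hom}. It also gives $\Theta(2t)\le n^{o(1)}e^{-2\lambda_1t}$ for such $t$, so that $t_*=(1+o(1))\log n/(2\lambda_1)$.

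For the complete $d$-ary tree, $\lambda_1=(1+o(1))(d-1)/n$ by \cite{NN}. The shuffle considered there picks a uniform edge and exchanges its cards with probability $1/2$. In continuous time this corresponds to the weights $1/(2(n-1))$, with cutoff at $\frac1{d-1}n^2\log n$. Cutoff at a diverging time passes from the continuous-time chain to the lazy one \cite{CSC}.
\end{proof}

\end{document}
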